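\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cK{\mathcal{K}}
\def\cW{\mathcal{W}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\bP{\mathbb{P}}
\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\wt{\widetilde}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\cliff}{Cliff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\title{On the degeneracy scheme of the Wahl map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arbarello, Bruno and Sernesi proved that, among Brill-Noether-Petri curves of genus $g\geq 12$, the Wahl map drops rank exactly on the closure of the locus of curves lying on K3 surfaces. We show that for $g\geq 13$ this is an equality of schemes, valid on the whole space of Brill-Noether general curves. The maximal minors of the Wahl map generate the ideal of the closure, and the closure is smooth of dimension $g+19$. In genus $10$ and $12$ the scheme defined by the minors is not reduced, but another improvement holds: a Brill-Noether-Petri curve with non-surjective Wahl map lies on a smooth K3 surface, and not only on a limit. Consequently Wahl's conjecture, in its original form, is true precisely for $g=8,9,10,12$.
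\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$. It is \emph{Brill-Noether general} if $h^0(L)h^1(L)\leq g$ for every line bundle $L$. It is \emph{Brill-Noether-Petri} (BNP) if, more strongly, all the maps $H^0(L)\otimes H^0(K_CL^{-1})\to H^0(K_C)$ are injective. Its \emph{Wahl map} is
\[
\Phi_C:\wedge^2H^0(K_C)\longrightarrow H^0(3K_C),\qquad s\wedge t\mapsto s\,dt-t\,ds .
\]
This map is not surjective if $C$ lies on a K3 surface \cite{W87,BM}. It is surjective for a general curve of genus $10$ or $\geq 12$ \cite{CHM}. After a suggestion of Voisin \cite{V92}, Wahl conjectured in \cite{W97} that a BNP curve of genus $g\geq 8$ lies on a K3 surface if and only if $\Phi_C$ is not surjective. Arbarello, Bruno and Sernesi \cite{ABS} proved this for $g\geq 12$, with limits of K3 surfaces allowed. Arbarello and Bruno \cite{AB} then showed that limits are needed in odd genus $g\geq 13$.

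Let $\cM_g^{BN}$ be the moduli stack of Brill-Noether general curves. Over it the Wahl maps form a homomorphism of vector bundles $\Phi$, and there are two natural closed substacks:
\begin{itemize}
\item $\cW_g$, defined by the minors of order $5g-5$ of $\Phi$;
\item $\cK_g$, the closure of the set of curves lying on a K3 surface, with its reduced structure.
\end{itemize}
The theorem of \cite{ABS} says that $\cW_g$ and $\cK_g$ have the same BNP points. One may hope to improve it in two ways: by showing that the Wahl map gives the \emph{equations} of $\cK_g$, or by removing the closure. We prove that in each genus $g\geq 10$ exactly one of the two improvements is true.

Call a surface $X\subset\bP^g$ an \emph{extension} of the canonical curve $C\subset \bP^{g-1}$ if it is not a cone and has $C$ as a hyperplane section. Let $\cP_g$ be the moduli stack of pairs $(X,C)$, where $C$ is Brill-Noether general and $X$ is any extension of $C$.

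\begin{thm}\label{main1}
Let $g\geq 13$ or $g=11$. Then $\cW_g=\cK_g$ as substacks of $\cM_g^{BN}$. This stack is smooth and irreducible of dimension $g+19$, and the forgetful map $\cP_g\to\cW_g$ is an isomorphism.
\end{thm}

Thus a family of Brill-Noether general curves, over a base which may be non-reduced, is a family of hyperplane sections of extensions if and only if the minors vanish on the base. Note that $\cK_g$ is smooth also at the curves which lie on no K3 surface. For $g=11$ the theorem says that $\cP_{11}\cong\cM_{11}^{BN}$.

\begin{thm}\label{main2}
Let $C$ be a Brill-Noether general curve of genus $12$, or a BNP curve of genus $10$. Then $C$ lies on a smooth K3 surface if and only if $\Phi_C$ is not surjective. In that case $\cW_g$ is not reduced at $C$.
\end{thm}

\begin{cor}\label{conj}
Let $g\geq 8$. Wahl's conjecture holds in genus $g$, without limits, if and only if $g\in\{8,9,10,12\}$.
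\end{cor}

Here is what was known. Cukierman and Ulmer \cite{CU} found the equality of divisors $\cW_{10}=4\cK_{10}$, which gives the non-reducedness in genus $10$. For $g=11$ and $g\geq13$, the forgetful map from pairs with $X$ a smooth primitively polarized K3 surface is birational onto its image \cite{CLM,M96}. Ciliberto, Dedieu and Sernesi \cite{CDS} identified its fibres in terms of $\coker\Phi_C$, and its ramification is studied further in \cite{FG}. They proved that $\Phi_C$ has corank one if $C$ lies on a K3 surface, $g\geq 38$ and $\cliff(C)\geq 3$. They asked whether the corank can exceed one for a Brill-Noether general curve of genus $11$ or $\geq 13$. Theorem \ref{main1} implies that it cannot. Information on the corank does not, however, determine the scheme structure of $\cW_g$ or the singularities of $\cK_g$. We do not decide whether $\cK_{10}$ and $\cK_{12}$ are smooth.

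The paper has two parts.

\medskip
\centerline{Part 1}
\medskip

The first part does not distinguish genus $12$ from the others. We write $\bP(\coker\Phi)$ for the stack of invertible quotients of the sheaf $\coker\Phi$.

\begin{thm}\label{smooth}
Let $g\geq 11$. Then $\cP_g\cong\bP(\coker\Phi)$, and this stack is smooth and irreducible of dimension $g+19$. The pairs in which $X$ has a non-rational singularity form a closed subset of codimension at least $2$.
\end{thm}

The isomorphism comes from carrying out Wahl's construction of extensions \cite{W97} over an Artin ring, using the vanishing theorem of \cite{ABS}. For smoothness we show that every extension of a Brill-Noether general curve is a local complete intersection. As in \cite{ABS}, we bound its singularities by restricting to $C$ some simple linear systems on a resolution, among them the pencil of cubics through eight points.

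\medskip
\centerline{Part 2}
\medskip

The fibres of $\cP_g\to\cM_g^{BN}$ are projective spaces, and a line in a fibre is a pencil of hyperplane sections of a threefold. By the minimal model program we show that the general member of such a pencil is a K3 surface with at most rational double points. In genus $10$ and $12$ a pencil always exists, and Theorem \ref{main2} follows.

In the other genera we must exclude these lines, on which the Hodge bundle has degree one. The range left open by \cite{CDS} is $g\leq 37$. Each vector of norm $2g-2$ in the lattice $E_8$ gives a modular form on the moduli space of K3 surfaces, the quasi-pullback of the Borcherds form. We show that all these forms have the same zeros on surfaces containing a Brill-Noether general curve. The quotient of two forms of different weights therefore trivializes a power of the Hodge bundle. By Theorem \ref{smooth} the trivialization extends to all of $\cP_g$, so there are no lines. In genus $12$ all the weights are equal. The use of the Borcherds form to exclude complete families is due to Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}. The dependence of the weight on the vector was exploited in \cite{GHS}, and was related to Mukai models in \cite{Ma}.

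\part{}

\section{Surfaces with canonical sections}\label{surfaces}

We work over $\bC$. The following facts are in \cite{E,W97,CDS}. An extension $X$ of $C$ is normal and arithmetically Cohen-Macaulay, and $\omega_X\cong\cO_X$. On its minimal resolution $S$ we have $K_S=-Z$, where $Z$ is effective and exceptional. In particular $Z\cap C=\emptyset$ and $\cO_C(C)=K_C$. If $Z=0$, then $S$ is a K3 surface and $X$ has at most rational double points; we call $X$ a \emph{K3 extension}. A non-hyperelliptic curve lies on a smooth K3 surface if and only if it has a K3 extension. If $Z\neq0$, then $S$ is birationally ruled and $K_S^2<0$.

The normal bundle sequence of $C\subset X$ has a class in
\begin{equation}\label{class}
(\coker\Phi_C)^\vee\cong H^0(N_C(-1))/H^0(T_{\bP^{g-1}}(-1)|_C)\subset H^1(C,-2K_C),
\end{equation}
where $N_C$ is the normal bundle of $C$ in $\bP^{g-1}$. We call it the \emph{class of $X$}. Suppose that $\cliff(C)\geq 3$. Then the ideal of $C$ is generated by quadrics with linear syzygies \cite{V88,Sch}, and $H^0(N_C(-k))=0$ for $k\geq 2$. A surface with hyperplane section $C$ then has class zero only if it is a cone \cite{CDS}.

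In this section we assume:
\begin{equation}\tag{H}
\text{$C$ is Brill-Noether general with $g\geq 11$, or BNP with $g=10$.}
\end{equation}
Then $\cliff(C)\geq3$. Let $X$ be an extension with $Z\neq 0$.

\begin{lemma}\label{BN}
Let $A$ be a divisor on $S$.
\begin{itemize}
\item[(i)] If $A\cdot C>0$, then $h^0(A)\geq\chi(A)$.
\item[(ii)] If $h^0(A)\geq j+1$ with $1\leq j\leq 3$, then $A\cdot C\geq j+jg/(j+1)$.
\item[(iii)] If $h^0(A)\geq2$ and $h^0(2A)\geq 4$, then $A\cdot C\geq 7$.
\end{itemize}
\end{lemma}

\begin{proof}
The curve $C$ is nef and $K_S\cdot C=0$, so $h^2(A)=0$ in (i). If $A\cdot C<C^2=2g-2$, then $H^0(S,A)$ injects in $H^0(C,A|_C)$, and (ii) is the Brill-Noether inequality. In (iii) it remains to exclude $g=10$, $A\cdot C=6$. In that case $K_C-2A|_C$ is effective by Riemann-Roch, which is impossible for a pencil on a BNP curve.
\end{proof}

Put $S_0=S$, and write $C_i$, $Z_i$ for the images of $C$, $Z$ on the surfaces $S_i$ defined as follows. As long as $S_{i-1}$ has Picard number at least $3$, choose on it a $(-1)$-curve whose intersection number $\mu_i$ with $C_{i-1}$ is minimal, and contract it to get $S_i$. We obtain
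\begin{equation}\label{seq}
S=S_0\to S_1\to\dots\to S_r ,
\end{equation}
where $S_r$ is geometrically ruled over a curve $\Gamma$ of genus $\gamma$.

\begin{lemma}\label{nef}
The divisor $C_i+\mu_iK_{S_i}$ is nef, and $1\leq\mu_1\leq\dots\leq\mu_r$.
\end{lemma}

\begin{proof}
The $K$-negative extremal rays of $S_{i-1}$ are spanned by $(-1)$-curves, and $C_{i-1}$ is nef. By the cone theorem $C_{i-1}+\mu_iK_{S_{i-1}}$ is nef. So is its image on $S_i$, whence $\mu_{i+1}\geq\mu_i$. Finally $\mu_1\geq1$ because the resolution is minimal.
\end{proof}

\begin{prop}\label{structure}
For every choice of \eqref{seq}, at most four of the $\mu_i$ are equal to $1$, and one of the following holds.
\begin{itemize}
\item[A)] $S$ is rational and $K_S^2\geq-4$.
\item[B)] $\gamma=1$ and $r=2$. The divisor $Z_r$ is a sum of two sections of square $0$, each of which has intersection number $1$ with $C_r$. The map $C\to\Gamma$ has degree $g$.
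\end{itemize}
\end{prop}

The proof occupies the next two subsections.

\subsection{Rational surfaces}
Let $\gamma=0$, and put $m=-K_S^2$ and $h=9+m$. The surface $S_{r-1}$ is the blow-up at one point of some $\mathbb F_e$ with $e$ odd. So its Picard group has an orthogonal basis $\ell,E_1,E_2$, of squares $1,-1,-1$, such that $K=-3\ell+E_1+E_2$ and $\ell-E_1$ is the class of a fibre. The classes $E_1$, $E_2$ and $\ell-E_1-E_2$ are effective by Riemann-Roch. Let $E_3,\dots,E_h$ be the total transforms on $S$ of the curves contracted by $S\to S_{r-1}$, in reverse order. By Lemma \ref{nef}, after possibly exchanging $E_1$ and $E_2$,
\[
C\sim d\ell-\sum\nu_iE_i,\qquad \nu_1\geq\dots\geq\nu_h\geq1,\qquad d\geq\nu_1+\nu_2+\nu_3 .
\]
Set $\omega_0=\ell$, $\omega_1=\ell-E_1$, $\omega_2=2\ell-E_1-E_2$, and $\omega_i=3\ell-E_1-\dots-E_i$ for $i\geq 3$. With $\nu=\nu_9$ we have
\[
C\sim P+\nu\omega_9-\sum_{i\geq10}\nu_iE_i,\qquad
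P=(d-\nu_1-\nu_2-\nu_3)\,\omega_0+\sum_{i=1}^8(\nu_i-\nu_{i+1})\,\omega_i .
\]
Put
\[
\varphi=\sum_{i\geq10}\nu_i,\qquad s=\sum_{i\geq10}\nu_i^2\leq\nu\varphi,\qquad \varepsilon=P\cdot\omega_1,\qquad a=C\cdot\omega_1=2\nu+\varepsilon .
\]
From $K_S\cdot C=0$ we get $P\cdot\omega_9=\varphi$ and $C\cdot\omega_8=\nu+\varphi$.

The classes $\omega_0,\dots,\omega_8$ have positive degree on $C$. Their Euler characteristics are $3,2,4$ for $i=0,1,2$, and $10-i$ for $i\geq3$. Lemma \ref{BN}, applied to $\omega_1$ and $\omega_8$, gives
\begin{equation}\label{two}
2g-2=P^2+2\nu\varphi-s\leq 4\min(a,\nu+\varphi)-6 .
\end{equation}
Also $P\cdot C=P^2+\nu\varphi\leq 2g-2$. By the same lemma, $P$ is a sum of at most three of the $\omega_i$, counted with multiplicity, and $P\neq3\omega_0$.

Consider the symmetric form
\[
\beta(x,y)=x\cdot y-\tfrac14\big[(x\cdot\omega_1)(y\cdot\omega_9)+(y\cdot\omega_1)(x\cdot\omega_9)\big],
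\]
so that $\beta(P,P)=P^2-\varepsilon\varphi/2$. Its values, for $3\leq i,j\leq 8$, are
\[
\begin{array}{c|cccc}
&\omega_0&\omega_1&\omega_2&\omega_j\\ \hline
\omega_0&-1/2&1/2&1/4&(j-3)/4\\
\omega_1&&0&1/2&1\\
\omega_2&&&0&(j-1)/4\\
\omega_i&&&&|i-j|/2
\end{array}
\]
Hence $\beta(P,P)\geq-2$. Now \eqref{two} gives $a\varphi/2-2\leq4a-6$, so $\varphi\leq7$.

Suppose that $m\geq5$. Then $5\leq\varphi\leq7$ and $s\leq13$. Since $2\nu\varphi-s\geq m(2\nu-1)$, the two inequalities in \eqref{two} give
\begin{equation}\label{three}
P^2\leq4\varepsilon-2\nu-1,\qquad P^2\leq4\nu+4\varphi-6-2\nu\varphi+s .
\end{equation}
If $P=2\omega_0$, the first one gives $\nu=1$ and $a=4$, whereas $a\geq6$. So if $\omega_0$ occurs in $P$, then either $P=2\omega_0+\omega_8$, or $\omega_0$ occurs once, together with some $\omega_j$ with $j\neq 3$. In all cases the table shows that $P^2\geq\varepsilon\varphi/2$. The first inequality in \eqref{three} then yields $3\varepsilon\geq4\nu+2$.

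If $\nu\geq2$, then $\varepsilon\geq4$ and $P^2\geq2\varphi$. For $\nu=2$ we have $s\leq3\varphi-10$, and \eqref{three} gives $P^2\leq3\varphi-8<2\varphi$. For $\nu\geq3$ it gives $P^2\leq6-2\varphi+s\leq9<2\varphi$. Therefore $\nu=1$, $s=\varphi$ and $P^2\leq3\varphi-2$. As $a\geq6$, this leaves $\varepsilon=4$ or $5$.

If $\varepsilon=5$, then $P$ is $\omega_0+\omega_i+\omega_j$ or $\omega_2+\omega_i+\omega_j$, with $i,j\geq6$. So $\beta(P,P)\geq5/2$, which contradicts $P^2\leq3\varphi-2$.

If $\varepsilon=4$, then $a=6$, so $g=10$ and $P^2+\varphi=18$. As $\chi(2\omega_8)=4$, Lemma \ref{BN}(iii) gives $\varphi\geq6$. Thus $\varphi=6$ and $\beta(P,P)=0$, which forces $P=2\omega_6$. Then $C\cdot\omega_6=9$ and $\chi(\omega_6)=4$, against Lemma \ref{BN}(ii).

We conclude that $m\leq4$. Moreover $\nu\geq2$, for otherwise $C\cdot\omega_8=1+m\leq5$. So at most $m$ of the $\mu_i$ equal $1$, and Proposition \ref{structure} holds in this case.

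\subsection{Irrational ruled surfaces}
Let $\gamma\geq1$. Let $\pi$ be the projection to $\Gamma$ and $F$ a fibre. Put $a=C\cdot F$, and now let $\varphi=\sum\mu_i=-K_{S_r}\cdot C_r$. By Lemma \ref{nef} we have $\mu_i\leq a/2$. If $a=1$, the fibres map to lines through a singular point, and $X$ is a cone. So $a\geq2$. Since $C_r+\frac a2K_{S_r}$ is numerically a multiple of $F$, one finds
\begin{equation}\label{genus}
2g-2=2a^2(\gamma-1)+\sum\mu_i(a-\mu_i).
\end{equation}

Suppose that $\gamma\geq2$. Pulling back a pencil of degree $k=\lfloor(\gamma+3)/2\rfloor$ from $\Gamma$, we get $a^2(\gamma-1)+1\leq g\leq2ak-2$. As $g\geq10$, this forces $g=10$ and $(\gamma,a)=(3,2)$ or $(2,3)$. In the first case the pencil contradicts Lemma \ref{BN}(iii). In the second case $r=0$, so the exceptional divisor $Z$ is twice the negative section $\sigma$. By adjunction $\cO_\sigma(\sigma)=-K_\Gamma$. Hence $C\sim3(\sigma+\pi^*K_\Gamma)$ and $K_C=3\pi^*K_\Gamma$, so $C$ is not BNP.

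Thus $\gamma=1$ and $r=-K_S^2\geq1$. Write $S_r=\bP(\mathcal E)$, and let $\sigma$ be a minimal section, with $\sigma^2=-e$. The divisor $Z_r\equiv2\sigma+eF$ is the locus of eigenlines of a non-zero traceless endomorphism of $\mathcal E$. So $\mathcal E$ is not stable, and $e\geq0$. If $e>0$, then $Z_r\cdot\sigma<0$ and $\sigma\subset Z_r$. If $e=0$, then $Z_r$ is a sum of two sections of square $0$, because the eigenvalues are constant. In that case we take for $\sigma$ one of these sections passing through the centre of $S_{r-1}\to S_r$; this centre lies on $Z_r$ because $Z_{r-1}$ is effective.

Put $t=C_r\cdot\sigma$, so that $\varphi=ae+2t$. The strict transform $\wt\sigma\subset S$ is disjoint from $C$. So $t$ is the sum of those $\mu_i$ whose centre lies on $\sigma$ or on a strict transform of it. Let $E_i$ now denote the total transform of the curve contracted by $S_{i-1}\to S_i$. We use the formula $\chi(x\sigma+yF)=(x+1)(y-ex/2)$ and the following remark.

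\medskip
$(*)$ \emph{If $A\cdot F\geq0$ and $A|_{\wt\sigma}$ is trivial, then $h^0(A)\geq\chi(A)+1$.}
\medskip

\noindent Indeed $h^2(A-\wt\sigma)=h^2(A)=0$, so $h^1(A)\geq h^1(\cO_{\wt\sigma})=1$. Whenever $A\cdot\wt\sigma=0$, we twist $A$ by $\Pic^0(\Gamma)$ to make it trivial on $\wt\sigma$.

Lemma \ref{BN}, applied to $2F$, gives $a\geq4$ and $g\leq4a-2$. By \eqref{genus},
\begin{equation}\label{low}
2g-2\geq(a-\mu_r)\varphi\geq a(ae+2t)/2 .
\end{equation}
Hence $\varphi\leq15$ and $e\leq3$. For $e\geq1$, the class $\sigma+eF$ has degree $ae+t$ on $C$, and it has at least $e+1$ sections by $(*)$.

\smallskip
\emph{The case $e=3$.} We get $3g\leq12a+4t-12$, which is incompatible with \eqref{low} for $a\geq4$.

\smallskip
\emph{The case $e=2$.} We get $2+a^2+4t\leq2g\leq6a+3t-6$. So $a=4$, $t=0$ and $g=9$, a contradiction.

\smallskip
\emph{The case $e=1$.} By $(*)$, Lemma \ref{BN}(iii) applies to $\sigma+F$, so $a+t\geq7$. From $g\leq2(a+t)-2$ and \eqref{low} we get $(a-2)(a-6)+2t(a-4)\leq0$. Hence $a=4$.

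\smallskip
\emph{The case $e=0$, $t\geq2$.} Put $b=a-\mu_r\geq a/2$, so that $g\geq tb+1$. The class $A_j=j\sigma+F-E_r$ has degree $jt+b$. By $(*)$ we have $h^0(A_j)\geq j+1$ and $h^0(2A_1)\geq4$. If $t=2$, then $A_2$ gives $4b+2\leq2g\leq3b+6$, so $g\leq9$. If $t\geq3$, then $A_1$ gives $t+b\geq7$ and $(t-2)(b-2)\leq1$. Hence $b=2$ and $a=4$.

\smallskip
In the last two cases we have found that $a=4$ and that $C$ has a pencil of degree $t+2e+2\geq7$. If $k$ of the $\mu_i$ equal $1$, then \eqref{genus} reads $g=2t+4e+1+k/2$, and the pencil forces $k\leq2$. As $t\geq5-2e$, there is a set $I$ of $2-e$ indices with $\mu_i=2$ and centre on $\sigma$. By $(*)$ the class $\sigma+2F-\sum_{i\in I}E_i$ has at least three sections, and its degree is $t+2e+4$. Thus
\[
4t+8e+2\leq2g\leq3t+6e+6,
\]
which contradicts $t+2e\geq5$.

We are left with $e=0$ and $t=1$. Then $\mu_r=1$ and $\varphi=2$, so $r=2$, and \eqref{genus} gives $a=g$. This completes the proof of Proposition \ref{structure}. \qed

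\subsection{The singularities}

\begin{cor}\label{lci}
Under {\rm(H)}, every extension $X$ of $C$ is a local complete intersection, and $H^0(X,\Omega_X)=0$, where $\Omega_X$ is the sheaf of K\"ahler differentials.
\end{cor}

\begin{proof}
Since the resolution is minimal, an exceptional curve which meets $Z$ is contained in $Z$. The singular points outside the image of $Z$ are rational double points.

In case A) we have $\chi(\cO_X)-\chi(\cO_S)=1$. So $Z$ contracts to a single Gorenstein point of geometric genus one. This point is minimally elliptic with fundamental cycle $Z$, and it is a complete intersection because $Z^2\geq-4$ \cite[Theorems 3.10 and 3.13]{La}.

In case B) the two sections are disjoint or equal. If they are disjoint, $Z$ consists of two disjoint elliptic curves of square $-1$. If they are equal, then $Z=2\wt\sigma+E$, where $\wt\sigma^2=-1$ and $E$ is a $(-2)$-curve meeting $\wt\sigma$ once. Contracting $\wt\sigma$ gives a Gorenstein surface on which the image of $E$ is an integral anticanonical curve of square $-1$. So, either way, each non-rational point arises by contracting an integral Cartier curve $Y$ of arithmetic genus one with $Y^2=-1$. Filter the local ring by the order of vanishing along $Y$. As $H^1(\cO_Y(-jY))=0$ for $j\geq1$, the theorem on formal functions identifies the graded ring with $\bigoplus_{j\geq 0} H^0(\cO_Y(-jY))$. This ring has three generators, so the point is a hypersurface singularity.

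Now $X$ is a normal local complete intersection, so $\Omega_X$ is torsion free and $H^0(\Omega_X)$ injects in $H^0(\Omega_S)$. The latter space is zero except in case B). In that case a non-zero $1$-form on $S$ restricts non-trivially to $\wt\sigma$. It cannot come from $X$, because $\wt\sigma$ maps to a point.
\end{proof}

\section{Deformations of pairs}\label{deform}

In this section $g\geq11$, and we prove Theorem \ref{smooth}. Fix the hyperplane $\bP^{g-1}=\{z=0\}\subset\bP^g$. Let $G\subset\PGL_{g+1}$ be its stabilizer, of dimension $g^2+g$, and let $G_0\subset G$ be the subgroup fixing it pointwise. Let $\cH$ be the open subscheme of the Hilbert scheme of $\bP^g$ which parametrizes extensions of Brill-Noether general canonical curves in $\bP^{g-1}$. By definition $\cP_g=[\cH/G]$.

\begin{prop}\label{iso}
Taking the class of an extension defines an isomorphism $\cP_g\to\bP(\coker\Phi)$.
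\end{prop}

\begin{proof}
Let $R$ be the canonical ring of $C$. The graded piece $T^1(R)_{-k}$ is a quotient of $H^0(N_C(-k))$. The piece $T^2(R)_{-k}$ is dual to $H^1(\mathcal I_C^2(k+1))$ by \cite[Corollary 1.6]{W97}. It is proved in \cite{ABS} that $H^1(\mathcal I_C^2(j))=0$ for $j\geq3$, if $g\geq11$ and $\cliff(C)\geq3$. Hence
\[
T^1(R)_{-k}=T^2(R)_{-k}=0\qquad\text{for }k\geq2 .
\]
Let $C_A\subset\bP^{g-1}_A$ be a deformation of $C$ over an Artin local ring $A$, with coordinate ring $R_A$. Then $R_A$ is $A$-flat, so it has a finite filtration with quotients $R$. By base change and the long exact sequences, $T^i(R_A/A;R_A)_{-k}=0$ for $i=1,2$ and $k\geq2$.

The identification \eqref{class} holds over any base. Indeed $T^1(R_A/A;R_A)_{-1}$ is the quotient of $H^0(N_{C_A}(-1))$ by $H^0(T_{\bP}(-1)|_{C_A})\cong A^g$. It is therefore the kernel of
\[
H^1(T_{C_A/A}(-1))\to H^1(T_{\bP}(-1)|_{C_A}).
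\]
This is a map of free modules. Its transpose is defined on the direct sum of $\wedge^2H^0(\omega_{C_A/A})$ and the module of quadrics containing $C_A$. It is the Wahl map on the first summand and zero on the second. So
\[
T^1(R_A/A;R_A)_{-1}=\operatorname{Hom}_A(\coker\Phi_{C_A},A).
\]
An element is non-zero modulo the maximal ideal exactly when it is a surjection. The same computation for arbitrary families defines the morphism in the statement.

Extensions are arithmetically Cohen-Macaulay. So an $A$-point of $\cH$ with hyperplane section $C_A$ is a graded deformation of $R_A$ over $A[z]$, with $\deg z=1$, whose first order term is a surjection $\coker\Phi_{C_A}\to A$. The obstruction to lifting a graded deformation from $A[z]/(z^k)$ to $A[z]/(z^{k+1})$ lies in $T^2_{-k}$, and $T^1_{-k}$ acts transitively on the isomorphism classes of liftings. Thus every first order term lifts to all orders, uniquely up to isomorphism, and the lifting is polynomial because it is graded.

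The isomorphisms are the substitutions $x_i\mapsto x_i+c_iz$. With the rescalings of $z$ they form $G_0(A)$. This group acts freely, as one sees on the first order terms in $H^0(N_{C_A}(-1))$. So our morphism is an equivalence on points with values in any Artin local ring. Both stacks are of finite type, hence it is an isomorphism.
\end{proof}

\begin{prop}\label{hilb}
The scheme $\cH$ is smooth of dimension $19+\dim\PGL_{g+1}$.
\end{prop}

\begin{proof}
By Corollary \ref{lci}, the normal sheaf $N$ of $X\subset \bP^g$ is locally free, the obstructions lie in $H^1(N)$, and there is an exact sequence
\[
0\to H^1(N^\vee)\to H^1(\Omega_{\bP^g}|_X)\to H^1(\Omega_X).
\]
By the Euler sequence the middle term is spanned by the hyperplane class, which has non-zero image in $H^1(C,\Omega_C)$. So $H^1(N^\vee)=0$. Also $H^0(N^\vee)\subset H^0(\Omega_{\bP^g}|_X)=0$. By duality $H^1(N)=H^2(N)=0$.

The virtual tangent bundle $\tau=T_{\bP^g}|_X-N$ has trivial determinant. The Riemann-Roch theorem for local complete intersections \cite[Corollary 18.3.1]{F} gives $c_2(\tau)=12\chi(\cO_X)=24$ and $\chi(\tau)=-20$. Hence $h^0(N)=(g+1)^2-2+20$.
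\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
By Propositions \ref{iso} and \ref{hilb}, $\cP_g\cong\bP(\coker\Phi)$ is smooth of dimension $g+19$.

The K3 extensions form an open subset of $\cH$. Let $\cH'$ be a component of its complement. After shrinking $\cH'$, the minimal resolutions form a smooth family of ruled surfaces $S$ with $h^0(T_S)$ constant. Locally $\cH'$ maps to the Kuranishi space of $S$, which is smooth because $h^2(T_S)=0$. Given $S$, the surface $X$ is determined by a line bundle and a basis of its $g+1$ sections up to a scalar, and $\operatorname{Aut}(S)$ acts freely on these data. Therefore
\[
\dim\cH'-\dim\PGL_{g+1}\leq\gamma+h^1(T_S)-h^0(T_S)=\gamma+10\chi(\cO_S)-2K_S^2 .
\]
In case B) of Proposition \ref{structure} the right side is $5$. In case A) it is at most $18$, and the inequality is strict. Indeed, a general deformation of $S$ is the blow-up of $\bP^2$ at $h\geq10$ general points, and it has no anticanonical divisor. So $\cH'$ has codimension at least $2$.

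Finally, let $X$ be a K3 extension. The class of $C$ is primitive in $\Pic(S)$. For if $C\sim kA$ with $k\geq2$ and $A^2=2c$, then
\[
h^0(A|_C)\,h^1(A|_C)\geq(c+2)\big((k-1)^2c+2\big)>k^2c+1=g .
\]
So $X$ deforms in $\bP^g$ to smooth primitively polarized K3 surfaces. These form an irreducible family, which is therefore dense in $\cH$. It meets $\cH$ by Lazarsfeld's theorem \cite{Lz}.
\end{proof}

\part{}

\section{Pencils of extensions}\label{pencils}

\begin{defin}
A \emph{pencil of extensions} of $C$ is an arithmetically Cohen-Macaulay threefold $V\subset\bP^{g+1}$ with linear section $C$, such that the hyperplane sections of $V$ through $C$ have non-zero, pairwise non-proportional classes.
\end{defin}

Such a threefold is smooth along $C$, hence normal, and $\omega_V=\cO_V(-1)$. If $g\geq11$, $\cliff(C)\geq3$ and $\Phi_C$ has corank at least $2$, then a pencil of extensions exists \cite[(2.1), (2.2)]{CDS}.

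\begin{prop}\label{mmp}
Assume {\rm(H)}. In a pencil of extensions of $C$, the general member is a K3 extension.
\end{prop}

We use Mella's $\sharp$-minimal model program \cite{Me}; see also \cite{CF}. We include the arguments needed here, and refer to \cite{KM} for the general theory.

\begin{proof}
Suppose not. Let $T_0\to V$ be a relative minimal model of a resolution. It is $\mathbb Q$-factorial and terminal, it is isomorphic to $V$ near $C$, and $K_{T_0}$ is nef over $V$. The general member $S_u$ of the pencil, pulled back to $T_0$, is smooth and avoids the singular points. Its canonical class is nef over $V$, so it is the minimal resolution of an extension. Fix such a member $S_{u_0}$.

\smallskip
\emph{Step 1: the program.} Consider pairs $(T,S)$ with the following properties. The threefold $T$ is projective, $\mathbb Q$-factorial and terminal. The surface $S$ is smooth and birationally ruled, lies in the smooth locus of $T$, and moves in a pencil. The divisor $S|_S$ is nef and big, and is positive on every $(-1)$-curve. The pair $(T_0,S_{u_0})$ has these properties.

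For such a pair $S$ is nef and $K_T+S$ is not. Let $f:T\to T'$ contract an extremal ray $R$ with $(K_T+S)\cdot R<0$, and suppose that $f$ is birational. The curves of $S$ contracted by $f$ are negative for $K_S$, so they are disjoint $(-1)$-curves.

If $S\cdot R=0$, there are no such curves, and the exceptional locus is disjoint from $S$. We perform the contraction or the flip, which changes nothing near $S$.

Let $S\cdot R>0$. A component $\Lambda$ of a one-dimensional fibre would satisfy $K_T\cdot\Lambda\geq-1$, because $R^1f_*\cO_T=R^1f_*\omega_T=0$ \cite[(2.3.2)]{Mo}. This contradicts $(K_T+S)\cdot\Lambda<0$. So $f$ contracts a divisor to a point $p$. Since $R^1f_*\cO_T(-S)=0$, the surface $S'=f(S)$ is normal, hence smooth. Take the local index one cover of $S'$ at $p$. The preimage of $S'$ is a Cartier divisor in a terminal threefold, so it is Cohen-Macaulay and its punctured germ is connected. That germ is \'etale over the simply connected punctured germ of $S'$, so the cover is trivial. Thus $S'$ is Cartier and $T'$ is smooth at $p$. The divisor $S'|_{S'}$ is the direct image of $S|_S$, and it inherits the required positivity.

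All these steps are $K_T$-negative, so the process ends with a Mori fibre space $f:T\to B$ on which $S$ is relatively ample. The map $T_0\dashrightarrow T$ is regular near $S_{u_0}$. It restricts to a birational morphism $S_{u_0}\to S$, which sends $C$ to a curve of class $S|_S$.

\smallskip
\emph{Step 2: $B$ is not a surface.} Otherwise $S$ has degree one on the general fibre. Then $S\to B$ contracts only disjoint $(-1)$-curves, and $B$ is smooth. The indeterminacy locus of $T_0\dashrightarrow B$ is disjoint from $S_{u_0}$, so it lies in finitely many members of the pencil. For general $u$ we obtain birational morphisms $S_u\to B$ which agree on $C$. They factor through the minimal sequence of blow-ups $B'\to B$ that makes the image of $C$ smooth.

The map $S_u\to B'$ is a sequence of $c$ contractions, each of multiplicity at most $1$ for the image of $C$. By Lemma \ref{nef} they can be taken as the first steps of \eqref{seq}. So $c\leq4$ by Proposition \ref{structure}. The normal sequence of $C\subset S_u$ is the pull-back of that of $C\subset B'$ along a non-zero map $K_C=N_{C/S_u}\to N_{C/B'}$. This map is a section of a fixed line bundle of degree $c\leq4$, so it is unique up to a scalar. The classes of the $S_u$ are then proportional, a contradiction.

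\smallskip
\emph{Step 3: $B$ is not a curve.} Otherwise, on a general fibre $Y$, both $S|_Y$ and $-K_Y-S|_Y$ are ample. So $(Y,S|_Y)$ is a plane with $\cO(1)$ or $\cO(2)$, or a quadric with $\cO(1)$. Then $S\to B$ is a ruling, and $C\to B$ has degree at most $4$. This contradicts (H) if $B$ is rational, and Proposition \ref{structure} if it is not.

\smallskip
\emph{Step 4: $B$ is not a point.} Otherwise $A=-(K_T+S)$ is an ample Weil divisor, $S\equiv\kappa A$ for some rational $\kappa>0$, and $S$ is a del Pezzo surface, say of degree $\delta$. Its anticanonical ring has generators and relations in degrees at most $\rho$, where $\rho=6,4,3$ for $\delta=1,2,3$, and $\rho=2$ for $\delta\geq4$.

We claim that $\kappa\leq\rho$. If not, Kawamata-Viehweg vanishing and duality give $H^i(T,kA-S)=0$ for $i\leq1$ and $k\leq\rho$. So $H^0(T,kA)\cong H^0(S,-kK_S)$ for these $k$. The generators and the relations lift, and they define a rational retraction $T\dashrightarrow S$ which is regular near $S$. Let $\Lambda$ be the closure of the component of a fibre through a general point of $S$. Then $S\cdot\Lambda=1$, so $\Lambda$ is rational, because $S$ moves. On a resolution of $T$ and of the retraction, the transform of $\Lambda$ has canonical degree $-2$. As $T$ is terminal, $-K_T\cdot\Lambda\geq2$. But $-K_T\cdot\Lambda=1+1/\kappa<2$. This proves the claim.

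The system $|-K_S|$ has dimension $\delta$, and its degree on $C$ is $\kappa\delta$. For $\delta=1,2,3$ this degree is at most $6,8,9$ respectively. This contradicts Lemma \ref{BN}(iii) in the first case and Lemma \ref{BN}(ii) in the other two. For $\delta\geq4$, the image of $C$ has arithmetic genus at most $\delta+1$. As $g\geq10$, it must be a smooth plane sextic, which (H) excludes.
\end{proof}

\section{A modular form without zeros}\label{modular}

Put $n=g-1$, and let
\[
L=2U\oplus2E_8(-1)\oplus\langle-2n\rangle,\qquad M=2U\oplus3E_8(-1).
\]
Here $L$ is the primitive cohomology lattice of a primitively polarized K3 surface of genus $g$. Let $\wt O^+(L)$ be the group of isometries which act trivially on $L^\vee/L$ and preserve a fixed component of the period domain. Borcherds \cite{Bo} constructed a modular form $\Psi$ of weight $12$ and character $\det$ for $O^+(M)$. Its divisor is the sum, with multiplicity one, of the hyperplanes $\alpha^\perp$, where $\pm\alpha$ runs over the roots of $M$, that is, the vectors of square $-2$.

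Let $w\in E_8$ be any vector, primitive or not, with $w^2=2n$. It defines an embedding $L\subset M$, sending the last generator to $w$. Let $N(w)$ be the number of roots of $E_8$ orthogonal to $w$; these are the roots of $M$ orthogonal to $L$. As in \cite{BKPS,GHS}, let $F_w$ be the restriction of
\[
\Psi(x)\Big/\prod_{\pm\alpha\perp L}(\alpha\cdot x)
\]
to the cone over the period domain of $L$. Every element of $\wt O^+(L)$ extends to $M$ by the identity on $L^\perp$. So $F_w$ is a non-zero modular form for $\wt O^+(L)$, with character $\det$ and weight $12+N(w)/2$.

\begin{lemma}\label{zeros}
Let $S$ be a K3 surface containing a Brill-Noether general curve $C$ of genus $g\geq11$, and let $x_0\in L\otimes\bC$ be a period of $(S,C)$. Near $x_0$, the form $F_w$ is a unit times $\prod(\alpha\cdot x)$, where $\pm\alpha$ runs over the roots of $L$ orthogonal to $x_0$. In particular its divisor near $x_0$ does not depend on $w$.
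\end{lemma}

\begin{proof}
Let $\alpha$ be a root of $M$ which is orthogonal to $x_0$ but not to $L$. We must show that $\alpha\in L$. Its orthogonal projection $\alpha'\in L^\vee$ satisfies $-2\leq\alpha'^2<0$. If $\alpha'\in L$, then $\alpha'^2=-2$ and $\alpha=\alpha'$.

Suppose that $\alpha'\notin L$. Since $H^2(S,\bZ)$ is unimodular, $\alpha'$ is the projection of an integral class $A$, which we may choose with $0<A\cdot C<2n$. This class is orthogonal to $x_0$, so it is algebraic. Put $B=C-A$. Then $A^2=\alpha'^2+(A\cdot C)^2/2n>-2$, and likewise $B^2>-2$. Write $A^2=2p-4$ and $B^2=2q-4$, with $p,q\geq2$. By Riemann-Roch, $h^0(A|_C)\geq p$ and $h^1(A|_C)=h^0(B|_C)\geq q$. So $t=g-pq\geq0$.

Put $y=(p-1)(q-1)$, so that $A\cdot B=y+t+2$. The inequality
\[
(A\cdot B)^2-A^2B^2=-2n\,\alpha'^2\leq4n
\]
becomes $(y+t)^2\leq4y$. Hence either $t=0$ and $y\leq4$, or $t=y=1$. In both cases $g=pq+t\leq2y+2+t\leq10$, a contradiction.
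\end{proof}

\begin{lemma}\label{E8}
If $n=10$ or $12\leq n\leq36$, then $N(w)$ is not constant on the vectors $w\in E_8$ with $w^2=2n$.
\end{lemma}

\begin{proof}
Number the Dynkin diagram so that $1,3,4,5,6,7,8$ is a chain and $2$ is joined to $4$. The Gram matrix of the fundamental weights $\varpi_i$ is
\[
\begin{pmatrix}
4&5&7&10&8&6&4&2\\
5&8&10&15&12&9&6&3\\
7&10&14&20&16&12&8&4\\
10&15&20&30&24&18&12&6\\
8&12&16&24&20&15&10&5\\
6&9&12&18&15&12&8&4\\
4&6&8&12&10&8&6&3\\
2&3&4&6&5&4&3&2
\end{pmatrix}.
\]
Write $[188]$ for $\varpi_1+2\varpi_8$, and so on. The roots orthogonal to such a vector form the root system obtained by deleting from the diagram the nodes that appear. The first table gives two vectors with different values of $N$.
\[
\begin{array}{c|cc|cc||c|cc|cc}
n&w&N&w'&N&n&w&N&w'&N\\ \hline
10&[5]&32&[188]&60&17&[128]&30&[67]&42\\
12&[38]&32&[77]&74&18&[37]&24&[111]&84\\
13&[27]&32&[118]&60&19&[26]&26&[778]&72\\
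14&[16]&30&[288]&42&20&[15]&24&[1188]&60\\
15&[4]&28&[178]&40&21&[168]&26&[23]&32\\
16&[58]&26&[13]&42&23&[57]&24&[138]&30
\end{array}
\]
By the four squares theorem there is always a vector of norm $2n$ in the first summand of $D_4\oplus D_4\subset E_8$, and it has $N\geq24$. So for the remaining $n$ it suffices to give one vector with $N<24$.
\[
\begin{array}{c|ccccccc}
n&22&24&25&26&27&28&29\\
w&[48]&[127]&[36]&[378]&[268]&[158]&[238]\\
N&20&22&20&22&22&18&22\\ \hline
n&30&31&32&33&34&35&36\\
w&[47]&[137]&[126]&[35]&[368]&[258]&[148]\\
N&16&22&18&20&16&18&16
\end{array}
\]
This covers all cases.
\end{proof}

For $n=11$, that is $g=12$, the only dominant vectors are $[12]$ and $[68]$, and both have $N=42$.

Let $\lambda$ be the Hodge line bundle on $\cP_g$, with fibre $H^0(X,\omega_X)$.

\begin{prop}\label{unit}
If $g=11$ or $13\leq g\leq37$, then $\lambda^k$ has a nowhere vanishing holomorphic section on $\cP_g$, for some $k\neq0$.
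\end{prop}

\begin{proof}
By Lemma \ref{E8} we can choose $w,w'$ with $k=(N(w)-N(w'))/2\neq0$. The quotient $F_w/F_{w'}$ is a meromorphic modular form of weight $k$ with trivial character. By Lemma \ref{zeros}, it is holomorphic and non-zero near the period of the resolution of any K3 extension in $\cH$.

On the open set of smooth surfaces in $\cH$, it therefore defines a $G$-invariant section $\theta$ of $\lambda^k$ without zeros. Near a surface with rational double points, the family has a simultaneous resolution after a finite base change, and there the period map is holomorphic. So $\theta$ and $\theta^{-1}$ are locally bounded, and they extend over all K3 extensions. By Theorem \ref{smooth}, $\cH$ is smooth and the remaining locus has codimension at least $2$. By Hartogs' theorem $\theta$ and $\theta^{-1}$ extend to $\cH$. They are still $G$-invariant, so they descend to $\cP_g$.
\end{proof}

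\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $\Phi_C$ has corank at least $2$ for some Brill-Noether general curve $C$. Then $C$ has a pencil of extensions $V$.

Let $g\geq38$. By Proposition \ref{mmp}, $C$ has a K3 extension. But a curve with $g\geq38$, $\cliff(C)\geq3$ and a K3 extension has Wahl map of corank one \cite[Corollary 2.10]{CDS}, a contradiction.

Let $g\leq37$. The total space of the pencil is a divisor of bidegree $(1,1)$ in $V\times\bP^1$, and it defines a morphism $\bP^1\to\cP_g$. By adjunction, its relative dualizing sheaf is the pull-back of $\cO_{\bP^1}(1)$. So $\lambda$ has degree one on $\bP^1$, which contradicts Proposition \ref{unit}.

Therefore the sheaf $\coker\Phi$ is locally cyclic. Locally it is $\cO/I$, where $I$ is its zeroth Fitting ideal, which is the ideal of $\cW_g$. Hence $\bP(\coker\Phi)=\cW_g$. By Theorem \ref{smooth}, $\cW_g\cong\cP_g$ is smooth and irreducible of dimension $g+19$, and the curves lying on a K3 surface are dense in it. So $\cW_g=\cK_g$.
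\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \cite{W87} we need only consider a curve $C$ with $\Phi_C$ not surjective. It is a limit of hyperplane sections of general primitively polarized K3 surfaces. This follows from Theorem \ref{smooth} for $g=12$, and from \cite{CU} for $g=10$. In these two genera the general K3 surface is a hyperplane section of a smooth Fano threefold in $\bP^{g+1}$ (Mukai; see \cite{Be}). So there is a family $\mathcal C$ of canonical curves over a discrete valuation ring $\cO$, with special fibre $C$, whose generic fibre is the section $u_0=u_1=0$ of a smooth Fano threefold $V_K$ over the fraction field $K$. We show that, in suitable coordinates, $V_K$ specializes to a pencil of extensions of $C$.

Let $f$ be a row of quadrics in $x_1,\dots,x_g$ generating the ideal of $\mathcal C$, and let $r$ be a matrix of linear forms generating their syzygies. Choose both over $\cO$, lifting a minimal presentation for $C$. The equations of $V_K$ and their syzygies have the form $f+f_1+f_2$ and $r+r_1$, where the subscript is the degree in $u_0,u_1$. They satisfy
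\begin{equation}\label{lift}
fr_1+f_1r=0,\qquad f_1r_1+f_2r=0,\qquad f_2r_1=0 .
\end{equation}
Write $f_1=u_0f_{10}+u_1f_{11}$. The $g$ rows $\partial f/\partial x_i$ are independent modulo the maximal ideal, because $C$ is not a cone. Together with $f_{10}$ and $f_{11}$ they are independent over $K$. Otherwise some hyperplane section of $V_K$ would have class zero, hence would be a cone with a point of embedding dimension $g$.

Intersect the $K$-span of these $g+2$ rows with the module of rows defined over $\cO$, and complete the $\partial f/\partial x_i$ to a basis of the intersection. After a linear change of $u_0,u_1$, and after adding linear forms in $u_0,u_1$ to the $x_i$, we may assume that $f_{10},f_{11}$ are the two new basis vectors. Then all $g+2$ rows are independent modulo the maximal ideal.

The entries of $f$ are independent modulo the maximal ideal, so the first equation in \eqref{lift} shows that $r_1$ is defined over $\cO$. Since $H^0(N_C(-2))=0$, multiplication by $r$ is injective on constant rows modulo the maximal ideal. The second equation then shows that $f_2$ is defined over $\cO$.

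Now reduce \eqref{lift} modulo the maximal ideal. All syzygies of $C$ lift, so we obtain a flat graded deformation of its canonical ring over $\bC[u_0,u_1]$. This is an arithmetically Cohen-Macaulay threefold with linear section $C$. The rows $f_{10},f_{11}$ give independent elements of \eqref{class}, so it is a pencil of extensions. By Proposition \ref{mmp}, $C$ lies on a smooth K3 surface.

We have also shown that $\Phi$ has corank at least $2$ at every point of $\cW_g$ near $C$. So, at its generic points, the ideal of $\cW_g$ lies in the square of the maximal ideal. As $\cW_g\neq\cM_g^{BN}$ by \cite{CHM}, it is not reduced at $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
A BNP curve of genus $8$ or $9$ is a transversal linear section of the Grassmannian $G(2,6)$ or of the Lagrangian Grassmannian $LG(3,6)$, respectively \cite{M93,M10}. By Bertini's theorem it lies on a smooth K3 surface. The cases $g=10,12$ are Theorem \ref{main2}.

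In every genus the general du Val curve is BNP and has an extension which is a rational surface \cite{ABFS}. So its Wahl map is not surjective. For $g=11$ and $g\geq13$, Theorem \ref{main1} shows that this is its only extension. Hence it lies on no K3 surface. For odd $g\geq13$ this is the result of \cite{AB}.
\end{proof}

\begin{rem}
At a K3 extension, the proofs of Propositions \ref{iso} and \ref{hilb} use only $g\geq11$ and $\cliff(C)\geq3$. Combined with \cite[Corollary 2.10]{CDS}, they give a statement with no Brill-Noether hypothesis. For $g\geq38$, the curves of Clifford index at least $3$ which lie on a K3 surface form an open subset of the degeneracy scheme of $\Phi$ in $\cM_g$, and this open subset is smooth of dimension $g+19$. The bound on the genus cannot simply be dropped here. A complete intersection of two general quartics in $\bP^3$ has genus $33$ and Wahl map of corank at least $2$, so it is a singular point of the degeneracy scheme.
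\end{rem}

\end{document}
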